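\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,enumitem,esint}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Tor}{\mathbf{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{Bounds on mixing in the plane at the endpoint $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
L\'eger proved that the first logarithmic Fourier moment of a passive scalar grows at most linearly when the velocity is bounded in $W^{1,p}$, $p>1$. We treat the endpoint $p=1$ on the two-dimensional torus. For divergence-free velocities bounded in $BV$, every logarithmic moment of order less than $6/11$ grows at most linearly. Consequently, mixing to scale $\varepsilon$ costs at least $|\log\varepsilon|^{6/11-o(1)}$ in the $L^1$ norm of the velocity gradient. The proof replaces the quadratic functional by a geometric variational one.
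\end{abstract}

\maketitle

\section{Introduction}

Let $u$ be a time-dependent velocity field on $\Tor^2=\mathbf R^2/\mathbf Z^2$ and let $\theta$ be a bounded solution of
\begin{equation}\label{eq:te}
\partial_t\theta+\dv(u\theta)=0,\qquad \dv u=0,\qquad \theta(0,\cdot)=\theta_0 .
\end{equation}
We write $\theta_t=\theta(t,\cdot)$ and measure the cost of stirring by
\[
\Lambda(t)=\int_0^t\norm{\nabla u(t',\cdot)}_1\,dt',
\]
where the norm means total variation if $u$ is only $BV$. Bressan \cite{Br} conjectured that the mixing scale is at least $\exp(-C\Lambda)$.

With $\norm{\nabla u}_p$, $p>1$, in place of $\norm{\nabla u}_1$, this was proved by Crippa and De Lellis \cite{CD}. L\'eger \cite{Le} obtained it from a bound on the case $a=1$ of the functional
\[
\calV_a(f)=\sum_{\xi\ne0}(\log|\xi|)^a\,|\hat f(\xi)|^2 .
\]
His main theorem, stated on $\mathbf R^d$, is
\begin{equation}\label{eq:leger}
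\calV_1(\theta_t)-\calV_1(\theta_0)\le C_p\norm{\theta_0}_\infty\norm{\theta_0}_{p'}\int_0^t\norm{\nabla u}_p\,dt',\qquad p>1 .
\end{equation}
Sharper versions for $p>1$ are in \cite{BN,MS,HS1}, and gradients in the Hardy space are treated in \cite{HSSS,BCDJ}.

At $p=1$ the situation is different. Bou-Rabee and Cooperman \cite{BC} recently mixed to scale $e^{-M\log M}$ at cost $O(M)$. This disproves the conjecture, and with it the case $p=1$ of \eqref{eq:leger}. The exponential bound does hold for shear flows \cite{Co}. For general $BV$ fields, Huysmans and Said \cite{HS2} bounded the mixing scale below by the reciprocal of a tower of exponentials whose height is exponential in $\Lambda$.

We show that in the plane L\'eger's linear growth survives at $p=1$ for $\calV_a$ whenever $a<6/11$ (Theorem~\ref{thm:main}). The mixing scale is then at least
\[
\exp\big(-C(1+\Lambda)^{b}\big)\qquad\text{for every } b>11/6
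\]
(Proposition~\ref{prop:mix}).

\section{Statement of main result}

For $f\in L^1(\Tor^2)$ put
\[
\omega(f,\delta)=\sup_{|h|\le\delta}\norm{f(\cdot+h)-f}_1,\qquad [f]_a=\sum_{n\ge1}n^{a-1}\omega(f,2^{-n}).
\]
For $a=1$ this is a version of the Bianchini seminorm used in \cite{HSSS}.

\begin{theorem}\label{thm:main}
Let $0<a<\gamma<6/11$. There is a constant $C$, depending only on $a$ and $\gamma$, such that for every $u\in L^1_{\rm loc}([0,\infty);BV(\Tor^2))$ and every bounded, weakly continuous solution of \eqref{eq:te}:
\begin{enumerate}[label={\alph*)}]
\item For $t\ge0$ and $0<\delta\le1/2$,
\[
\omega(\theta_t,\delta)\le10\,\omega(\theta_0,\delta^{1/7})+C\norm{\theta_0}_\infty\frac{1+\Lambda(t)}{|\log\delta|^{\gamma}} .
\]
\end{enumerate}
It follows that:
\begin{enumerate}[label={\alph*)},resume]
\item $[\theta_t]_a\le C[\theta_0]_a+C\norm{\theta_0}_\infty(1+\Lambda(t))^{a/\gamma}$, and $\calV_a(\theta_t)\le C\norm{\theta_0}_\infty[\theta_t]_a$.
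\item If $[\theta_0]_a<\infty$ and $\sup_t\norm{\nabla u(t,\cdot)}_1<\infty$, then $\calV_a(\theta_t)=O(1+t)$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \cite{BC}, part a) is false for $\gamma=1$. We do not determine the optimal exponent, and the proof is specific to dimension two.
\end{remark}

\section{Proofs}

We approximate $\theta\in[0,1]$ by superpositions of simple functions, the coverages of what we call bodies, with a preference for large bodies. The quality $\calF(\theta)$ of the best approximation takes the place of $\calV_1$. We bound its rate of decrease by moving each body with the flow and trimming it.

Let $q$ be a large integer and set
\[
J=q^2,\quad K=q^6,\quad G=JK,\quad N=q^{11},\quad L=\lceil400\log_2q\rceil,\quad\alpha=10^{-6}.
\]
We write $\lesssim$ for an inequality up to an absolute constant $C$, and $\lessapprox$ for one up to a factor $CL^C$. Let $\eta(x)=\frac3\pi(1-|x|)_+$, $\eta_r=r^{-2}\eta(\cdot/r)$ and $P_jf=\eta_{2^{-j}}*f$. For a function $\mu\ge0$ we write $\mu(E)=\int_E\mu$. Small subsets of the torus are identified with subsets of the plane.

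\subsection{The velocity near one square}

For a matrix $M$ let $|M|$ be the Euclidean norm, and let $\norm M_\diamond$ be $|M|$ plus the sum of the singular values. Let $v$ be smooth and divergence-free, with $(\nabla v)_{ij}=\partial_jv_i$. For a square $Q$ of side $r$ and centre $y_Q$ put
\[
B_Q=B(y_Q,2^{10}r),\qquad\chi(y)=\Big(1-\frac{|y-y_Q|}{2^{10}r}\Big)_+,\qquad M_Q=\int\chi\nabla v .
\]
Since $M_Q$ is trace-free, there are orthonormal coordinates, the \emph{frame of $Q$}, in which
\[
M_Q=|M_Q|\hat M_Q,\qquad\hat M_Q=\begin{pmatrix}0&m_1\\m_2&0\end{pmatrix},\qquad m_1\ge|m_2|,\quad m_1^2+m_2^2=1 .
\]
This form is unchanged if the frame is rotated by $\pi$. Write $v=(f,g)$ in the frame, choose $\varsigma=\pm1$ with $\varsigma m_2\ge0$, and define the \emph{defect}
\[
\nu_Q=\norm{\nabla v}_\diamond-\hat M_Q:\nabla v-\partial_2f-\varsigma\partial_1g,\qquad
d_Q=\int\chi\nu_Q=\int\chi\norm{\nabla v}_\diamond-\norm{M_Q}_\diamond .
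\]
The sum of the singular values of $\nabla v$ is at least $|\partial_2f|+|\partial_1g|$. Hence, with $Y=\nabla v-\hat M_Q|\nabla v|$,
\begin{equation}\label{eq:def}
0\le|\nabla v|-\hat M_Q:\nabla v\le\nu_Q,\qquad|Y|^2\le2|\nabla v|\nu_Q,\qquad\varsigma\partial_1g\ge-\nu_Q .
\end{equation}
By Young's inequality, for unit vectors $e,e'$,
\begin{equation}\label{eq:mono}
e'\cdot\hat M_Qe\ge c>0\quad\Longrightarrow\quad\partial_e(e'\cdot v)\ge\tfrac c2|\nabla v|-c^{-1}\nu_Q .
\end{equation}
Averaging over translations shows that some grid of squares of side $2^{-j}$ satisfies
\begin{equation}\label{eq:grid}
\sum_Qd_Q\lesssim\int\norm{\nabla v}_\diamond-\int\norm{\nabla P_{j-10}v}_\diamond .
\end{equation}

In the next two lemmas we rescale lengths and velocities so that $r=1$, and take $y_Q=0$. We put $I\psi=|\cdot|^{-1}*\psi$ and $I_Q=I(\nu_Q\ind_{B_{100}})$.

\begin{lemma}\label{lem:osc}
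For $y\in B_{20}$ and any constant vector $\bar v$,
\[
|v(y)-\bar v|\lesssim\int_{B_{40}}|v-\bar v|+I_Q(y).
\]
Moreover $I_Q\le C\sqrt K\,d_Q+e_Q$, where $e_Q\ge0$ and $\int e_Q\lesssim d_Q/\sqrt K$.
\end{lemma}

\begin{proof}
Let $\varpi\lesssim t^{-2}$ be a probability density supported in $B(y,Ct)\cap B_{100}$. Suppose that $\partial_eF\ge-C\nu_Q$ for all directions $e$ from $y$ to this support. Integration along segments gives
\begin{equation}\label{eq:cone}
F(y)\le\int F\varpi+CI_Q(y).
\end{equation}
By \eqref{eq:mono} this applies to $F=2f\pm g$ with the unit disc centred at $y+(0,10)$, and to $-F$ with the unit disc centred at $y-(0,10)$. This proves the first claim. For the second, split the kernel of $I$ at distance $K^{-1/2}$.
\end{proof}

The component $g$ is much smaller when most of the gradient lies on a single thin sheet.

\begin{lemma}\label{lem:sheet}
Let $h$ be $\frac1{100}$-Lipschitz, let $\Sigma=\{|y_2-h(y_1)|\le2^{-L/2}\}$, and let $D\subset B_{10}$ be a disc of radius $\alpha/2$. Put
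\[
\mu'=\int_{\Sigma^c}\chi|\nabla v|,\qquad\epsilon=q^{-100}\int_{B_Q}|\nabla v|,\qquad
\Gamma=\sqrt{d_Q\mu'}+d_Q+\int_D|\nabla v|+\epsilon .
\]
There are a constant $\bar g$ and functions $g_0,g_1\ge0$ such that $|g-\bar g|\le g_0+g_1$ on $B_{40}$, $\int g_0\lesssim\epsilon$, and the integral of $g_1$ along any segment or convex curve in $B_{40}$ is $\lesssim L\Gamma$.
\end{lemma}

\begin{proof}
It is enough to prove $|g-\bar g|\lesssim\Gamma+I\psi+g_0$ on $B_{40}$, with $\psi\ge0$, $\int\psi\lesssim\Gamma$ and $\int g_0\lesssim\epsilon$. Indeed, the part of the kernel at distance less than $q^{-100}$ can be put in $g_0$, since $\Gamma\lesssim q^{100}\epsilon$. The rest of the kernel has integral $\lesssim L$ along the curves in question. Let $C_1$ be a large absolute constant.

\emph{Case 1: $\int_{B_{100}}|\nabla v|\le C_1(\mu'+d_Q)$.} Then $\int_{B_{100}}|Y|\lesssim\Gamma$. Let $\varphi_1,\varphi_2$ range over finitely many smooth probability densities on $(-50,50)$, and consider $\int\varphi_1(y_1)\varphi_2(y_2)|\nabla v|$. Up to $O(\Gamma)$, its product with $m_2$ is $\int\varphi_1\varphi_2\,\partial_1g$. Since $\partial_2g=Y_{22}$, two integrations by parts show that changing $\varphi_2$ changes this by $O(\Gamma)$. In the same way, since $\partial_1f=Y_{11}$, changing $\varphi_1$ changes the product with $m_1$ by $O(\Gamma)$. Comparing with a product density supported in $D$, we get $|m_2|\int_{B_{40}}|\nabla v|\lesssim\Gamma$. As
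\begin{equation}\label{eq:dg}
|\nabla g|\le|Y|+|m_2||\nabla v|,
\end{equation}
we can take $\psi=|\nabla g|\ind_{B_{40}}$ and $\bar g=\fint_{B_{40}}g$.

\emph{Case 2: the opposite inequality holds.} Then $\Sigma$ meets $B_{100}$, so $|h|\le120$ on $[-2^{10},2^{10}]$. By \eqref{eq:def}, also $|M_Q|>C_1\mu'/2$. The two components $\Omega^\pm$ of $B_Q\setminus\Sigma$ are star-shaped with respect to the discs $B((0,\pm500),100)$. Let $g^\pm$ be the means of $g$ on these discs. For $y\in\Omega^\pm$,
\begin{equation}\label{eq:star}
|g(y)-g^\pm|\lesssim\int\frac{|\nabla g(z)|}{|y-z|}\,dz,
\end{equation}
where $z$ runs over the convex hull of $y$ and the disc. There $|y-z|\lesssim\chi(z)$, because $\chi$ is concave on $B_Q$. Integrating in $y$ gives
\[
\int_{\Omega^\pm}|g-g^\pm|\lesssim X:=\int_{\Sigma^c}\chi|\nabla g| .
\]
The Cauchy--Schwarz and Sobolev inequalities give $\int_{\Sigma\cap B_Q}|g-g^+|\lesssim\epsilon$.

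By the choice of frame, $\int(g-g^+)\partial_2\chi=0$, whereas $\int_{\Omega^-}\partial_2\chi\gtrsim1$. Therefore $|g^+-g^-|\lesssim X+\epsilon$, and then
\[
|m_2||M_Q|=\Big|\int(g-g^+)\partial_1\chi\Big|\lesssim X+\epsilon .
\]
By \eqref{eq:dg},
\[
X\le\sqrt{2d_Q\mu'}+|m_2|\mu'\le\sqrt{2d_Q\mu'}+C(X+\epsilon)/C_1 .
\]
For large $C_1$ this yields $X\lesssim\Gamma$. We conclude by \eqref{eq:star}, with $\bar g=g^+$, $\psi=|\nabla g|\ind_{B_{600}\setminus\Sigma}$ and $g_0=|g-g^+|\ind_{\Sigma\cap B_{40}}$.
\end{proof}

\subsection{Bodies}

Fix a small size $R=2^{-k}$ and unit vectors $\xi_1,\xi_2,\xi_3$ with sum zero. Let $\ell_*$ be the last index for which $s_\ell\ge2^{-J-2L}R$ below. For $0\le\ell\le\ell_*$ and $1\le i\le J$ put
\begin{align*}
s_\ell&=(1+\alpha/10)^{-\ell}R,&t_\ell&=\alpha s_\ell,&a_\ell&=1/J+s_\ell/R,\\
r_i&=2^{-L-i}R,&\kappa_i&=K^{i/J},&\zeta_i&=\kappa_i/(10K).
\end{align*}

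\begin{definition}
A \emph{body} of size $R$ consists of a centre $c$ and, for $m=1,2,3$:
\begin{itemize}
\item a Borel set $Z_m$ of \emph{vertices} and a Borel function $\rho_m$ on it, with
\begin{equation}\label{eq:rho}
0\le\rho_m(x)\le1-\frac{|x-c-R\xi_m|}{\alpha^2R};
\end{equation}
\item for each $i$, a finite family $\calA_{m,i}$ of compact convex sets of diameter at most $r_i/2$, called \emph{patches}.
\end{itemize}
\end{definition}

Write $\langle z\rangle=\min(1,z_+)$, and let suprema over empty sets be zero. The \emph{coverage} of the body is the function
\begin{equation}\label{eq:W}
\begin{split}
W(y)={}&\sum_{m,\ell}a_\ell\sup_{x\in Z_m}\Big\langle2+\rho_m(x)-\frac{|y-x+s_\ell\xi_m|}{t_\ell}\Big\rangle\\
&+\sum_{m,i}\frac{\kappa_i}{JG}\sup_{A\in\calA_{m,i}}\Big\langle2-\frac{\dist(y,A)}{\zeta_ir_i}\Big\rangle .
\end{split}
\end{equation}
It satisfies $W\lesssim1$ and $|\nabla W|\lesssim2^{J+2L}/R$. The \emph{reward} of the body is
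\[
\calR=\sum_m\int_{Z_m}\Big(\rho_m-\frac LJ\sum_{i}(1-b_{m,i})\Big)dx-\frac{c_0}J\sum_{m,i}r_i^2\,\#\calA_{m,i}-2A_0,
\]
where
\[
b_{m,i}=\sup_{A\in\calA_{m,i}}\eta_{\zeta_ir_i}*\ind_A,\qquad A_0=\tfrac\pi3\alpha^4R^2 .
\]
Each of the three integrals is at most $A_0$. So $\calR\le A_0$, and $\calR\le0$ if some $Z_m$ is empty.

The \emph{standard body} has the largest possible $Z_m$ and $\rho_m$. Its patches are the discs of diameter $r_i/2$ that meet $Z_m$ and are centred on a square lattice of spacing $r_i/10$. Then $b_{m,i}=1$ on $Z_m$. We fix the absolute constant $c_0$ so small that this body has $\calR\ge A_0/2$. It then has $\calR\ge c_1\int W$ for an absolute $c_1>0$.

Call a body \emph{clean} if:
\begin{enumerate}[label=(C\arabic*)]
\item each $Z_m$ is nonempty, and $\sum_i(1-b_{m,i})\le J/L$ on $Z_m$;
\item a square of side $r_i$ meets $\lesssim L$ patches of $\calA_{m,i}$;
\item each $A\in\calA_{m,i}$ is the closed convex hull of its points within $\zeta_ir_i$ of $Z_m$.
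\end{enumerate}

\begin{lemma}\label{lem:clean}
A body with positive reward can be replaced by a clean one without increasing the coverage or decreasing the reward. For a clean body,
\begin{equation}\label{eq:plateau}
\kappa_i\lessapprox1+GW\qquad\text{on}\quad\calN_{m,i}:=\{\dist(\cdot,Z_m)\le2^{L/2}r_i\}.
\end{equation}
\end{lemma}

\begin{proof}
Delete the vertices that violate the inequality in (C1); the integrand in $\calR$ is negative there. Delete a patch if doing so does not decrease $\calR$. Repeat both operations until neither applies, which takes finitely many steps. Each remaining patch of $\calA_{m,i}$ is then the only one to attain a positive $b_{m,i}$ on a nearby set of area at least $c_0r_i^2/L$. These sets are disjoint, which gives (C2). Finally, replace each patch by the hull in (C3). This does not change $b_{m,i}$ on $Z_m$.

If $i\le4J/L$, then $\kappa_i\lesssim1$. Otherwise let $x\in Z_m$. By (C1), at least $J/L$ indices $i'\in[i-3J/L,i-L]$ have $b_{m,i'}(x)>0$. Each of them contributes $\gtrsim\kappa_i/(JG)$ to $W$ on $B(x,\zeta_{i'}r_{i'}/2)$, a disc of radius larger than $2^{L/2}r_i$.
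\end{proof}

\subsection{Moving a body}

Fix a smooth divergence-free field $U$, with flow $X_\tau$, and put $\mu=|\nabla U|$ and $U_j=P_{j+L}U$. For each $j$ fix a grid $\calQ_j$ of side $2^{-j}$, whose frames and defects are computed from $v=U_j$. Fix one more grid $\calQ$, of side $R$, for which they are computed from $v=U$.

Given a clean body, let $T\in\calQ$ contain $c$, and let $d_j$ be the sum of $d_Q$ over the squares of $\calQ_j$ that meet $B(c,2R)$. Put $\sm=\mu(B(c,3R))$, $\sw=\int W\mu$ and
\begin{equation}\label{eq:E}
\mathcal E=J\sw+\frac{\sm}K+Jd_T+\sqrt K\sum_{h=0}^{J+3L}(1+J2^{-h})\,d_{k+h}.
\end{equation}

\begin{prop}\label{prop:move}
For small $\tau>0$ there are bodies of size $R$, with coverage $W_\tau$ and reward $\calR_\tau$, such that
\[
(\calR-\calR_\tau)_++G\int(W_\tau\circ X_\tau-W)_+\lessapprox\tau\mathcal E+O(\tau^2).
\]
The remainder and the range of $\tau$ depend only on $q$, $k$ and $\norm U_{C^2}$.
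\end{prop}

The \emph{arm} of $x\in Z_m$ is the segment of points $x-s\xi_m$, $s_{\ell_*}\le s\le R$. All arms end in $\overline B(c,\alpha^2R)$. Let $E_\ell$ be the union of the discs $B(x-s_\ell\xi_m,t_\ell)$ over all $m$ and $x\in Z_m$. The disc of radius $0.9\alpha s$ about the arm point with parameter $s$ lies in some $E_\ell$ with $s\le s_\ell\le2s$. By \eqref{eq:W},
\begin{equation}\label{eq:cores}
\sum_\ell\mu(E_\ell)\le J\sw,\qquad\mu(E_\ell)\le10\sw\quad\text{if }s_\ell\ge R/10 .
\end{equation}

We first show that $\mu$ near the body is controlled by $\mu$ on the arms. Call a unit vector $b$ a \emph{normal} if $|\hat M_T^\top e'-\lambda b|\le10^{-4}$ for some unit vector $e'$ and some $\lambda\ge1/\sqrt2$. The second axis of the frame of $T$ is a normal, and $-b$ is a normal whenever $b$ is. Say that $y$ is \emph{guarded by $E$ at scale $s$} if there are a normal $b$ and points $p^\pm$ with
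\[
\pm(p^\pm-y)\cdot b\ge10^{-3}\max(s,|p^\pm-y|),
\]
joined by a path of length at most $10s$ whose $\alpha s/100$-neighbourhood lies in $E$.

\begin{lemma}\label{lem:guard}
Let $S,E\subset B(c,2R)$ and $s\le R$. If every point of $S$ is guarded by $E$ at scale $s$, then
\[
\mu(S)\lesssim\mu(E\cap S')+\nu_T(S'),\qquad S'=(S+B_{Cs})\cap B(c,3R).
\]
\end{lemma}

\begin{proof}
Let $y\in S$. Integrate the tangential derivative of $e'\cdot U$ along the loop that goes straight from $p^-$ to $y$, then straight to $p^+$, and returns along the path. The integral is zero. On the two segments the integrand is at least $10^{-4}\mu-C\nu_T$ by \eqref{eq:mono}, and on the path it is at least $-\mu$. Averaging over translations of the loop by at most $\alpha s/100$ gives
\[
\mu(B(y,\alpha s/200))\lesssim\mu(E\cap B(y,Cs))+\nu_T(S'\cap B(y,Cs)).
\]
Now sum over a maximal $\alpha s/200$-separated subset of $S$.
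\end{proof}

Call $m$ \emph{parallel} if $|\xi_m\cdot b|\le1/4$ for some normal $b$. The other two vectors $\xi_{m'}$ then have scalar products with $b$ above $0.7$ and below $-0.7$. Take $p^\pm$ with parameter $R/10$ on arms of these two types, and join them along the arms through $c$. Lemma~\ref{lem:guard} at scale $R$, together with \eqref{eq:cores}, gives
\begin{equation}\label{eq:par}
\mu\big([c,c+R\xi_m]+B_{R/10}\big)\lesssim\sw+d_T\qquad\text{if $m$ is parallel.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:move}]
Move the centre with velocity $\dot c=\fint_{B(c,\alpha R/2)}U$. We treat one $m$ at a time and drop it from the notation. All speeds chosen below are bounded in terms of $q$, $k$ and $\norm U_{C^1}$, which gives the uniformity of the remainders.

\smallskip
\emph{Step 1: vertices and arms.} Write $p_\ell=x-s_\ell\xi$ and $V_\ell(x)=\fint_{B(p_\ell,t_\ell)}U$. Move the vertices by the flow $\Psi_\tau$ of the divergence-free field $V=V_{\ell_*}$. Poincar\'e's inequality for consecutive discs gives
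\[
\max_\ell\frac{|V(x)-V_\ell(x)|}{t_\ell}+\frac{|V(x)-\dot c|}R\lesssim\sigma(x):=\sum_\ell\fint_{B(p_\ell,100t_\ell)}\mu .
\]
Choose $j=j(\ell)$ with $2^{-j}\le t_\ell<2^{1-j}$, and let $Q_\ell\in\calQ_j$ contain $p_\ell$. By Lemma~\ref{lem:osc} for $U_j$, for $y\in B(p_\ell,4t_\ell)$,
\[
\frac{|U(y)-V(x)|}{t_\ell}\le\tilde\sigma(x)+e_\ell(y),\qquad\tilde\sigma=C\sigma+C\sqrt K\sum_\ell\frac{d_{Q_\ell}}{|Q_\ell|}.
\]
Here $e_\ell$ collects the functions $e_Q$ and $2^j|U-U_j|$. It does not depend on $x$, and
\[
\int e_\ell\lesssim d_{j(\ell)}/\sqrt K+2^{-L}\sm .
\]

Set $\rho_\tau(\Psi_\tau x)=\rho(x)-\tau\tilde\sigma(x)-C'\tau^2$, with $C'$ large enough to preserve the upper bound in \eqref{eq:rho}. Delete the vertices where $\rho_\tau<0$; this can only increase the reward. Along $X_\tau$, the $\ell$-th term of \eqref{eq:W} then increases by at most $\tau a_\ell e_\ell+O(\tau^2)$. Since $G=JK$, we have $G\sum a_\ell\int e_\ell\lesssim\mathcal E$.

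The decrease of $\rho$ lowers the reward by at most $\tau\int_Z\tilde\sigma+O(\tau^2)$. The second term of $\tilde\sigma$ has integral $\lesssim\mathcal E$. For the first,
\[
\int_Z\sigma\le\sum_\ell\mu(S_\ell),\qquad S_\ell=Z-s_\ell\xi+B_{100t_\ell},
\]
and there are $O(J)$ terms. If $m$ is parallel, we use \eqref{eq:par}. Otherwise choose a normal with $\xi\cdot b>1/4$.
\begin{itemize}
\item If $2s_{\ell_*}\le s_\ell\le R/2$, each point of $S_\ell$ is guarded at scale $s_\ell$, with $p^\pm$ the points of its arm with parameters $s_\ell/2$ and $2s_\ell$.
\item If $s_\ell>R/2$, it is guarded at scale $R$. Take $p^+$ on its arm with parameter $R/4$, and $p^-$ with parameter $R/2$ on an arm with $\xi_{m'}\cdot b\le-1/8$.
\item For the $O(1)$ remaining indices, $S_\ell\subset\calN_J$, where $1\lessapprox JW$ by \eqref{eq:plateau}.
\end{itemize}
Lemma~\ref{lem:guard} and \eqref{eq:cores} now give $\int_Z\sigma\lessapprox J\sw+Jd_T$.

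\smallskip
\emph{Step 2: trimming a patch.} Fix $A\in\calA_i$, put $j=k+L+i$, and choose $Q\in\calQ_j$ meeting $A$. Use the frame of $Q$ and units in which $r_i=1$, and write $\kappa=\kappa_i$, $\zeta=\zeta_i$. Let $B^+$ be the dilate of $B_Q$ by a large absolute factor. The \emph{depth} of a point $y$ is $t(y)=\max_{z\in A}z_2-y_2$.

Suppose that for a constant vector $\bar U$, constants $S_0,S\ge0$ and a function $e\ge0$,
\begin{equation}\label{eq:key}
|n\cdot(U_j(y)-\bar U)|\le S_0+|n_1|\,\vartheta(y)+e(y),\qquad\vartheta(y)=\frac S{t(y)+10\zeta},
\end{equation}
for all $y\in A+B_{3\zeta}$ and all unit vectors $n$. The same then holds for $U$ and $V$, with $e$ replaced by $\tilde e=e+|U-U_j|+|V-U|$. The added terms have integral $\lesssim2^{-L}\mu(B^+)$ on $B_{20}$. Put
\[
H_A=S_0+LS+K\int_{\partial A+B_{3\zeta}}\tilde e .
\]
Let $h_A$ be the support function of $A$. Replace $A$ by $A'+\tau\bar U$, where
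\[
A'=\{y\in A:F_n(y)\le0\ \text{for all unit }n\},\qquad F_n(y)=n\cdot y-h_A(n)+\tau S_0+2\tau|n_1|\vartheta(y).
\]
This set is convex because $\vartheta$ is convex. It is obtained by taking the inner parallel set at distance $\tau S_0$ and then shortening each horizontal chord by $2\tau\vartheta$ at both ends. Hence $|A\setminus A'|\lesssim\tau(S_0+LS)$. Also $\int_{\partial A}|n_1|\vartheta\lesssim LS$, with $n$ the outer normal, so \eqref{eq:key} gives
\[
\int|\nabla(\eta_\zeta*\ind_A)\cdot(V-\bar U)|\lesssim H_A .
\]
The replacement therefore lowers the reward by $\lesssim\tau LH_A/J+O(\tau^2)$.

Next let $\delta=\dist(y,A)\in(0,3\zeta)$, and let $n$ be the direction to $y$ from its nearest point in $A$. Put $y'=X_\tau y-\tau\bar U$. By \eqref{eq:key}, and because $|\nabla\vartheta|\le\vartheta/(6\zeta)$ near $y$,
\begin{align*}
F_n(y')&\ge\delta+\tau|n_1|\vartheta(y)-\tau\tilde e(y)-O(\tau^2),\\
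|\nabla F_n(y')|&\le1+\tau|n_1|\vartheta(y)/(3\zeta)+O(\tau^2).
\end{align*}
Since $F_n$ is convex and nonpositive on $A'$,
\[
\dist(y',A')\ge F_n(y')/|\nabla F_n(y')|\ge\delta-\tau\tilde e(y)-O(\tau^2).
\]
As $\kappa/\zeta=10K$, this patch contributes $\lesssim\tau H_A/J+O(\tau^2)$ to $G\int(W_\tau\circ X_\tau-W)_+$.

When the scaling is undone, $H_A$ is multiplied by $r_i^2$, as are the integrals of $\mu$ and the defects. It remains to arrange that
\begin{equation}\label{eq:goal}
\frac1J\sum_i\sum_{A\in\calA_i}H_A\lessapprox\mathcal E .
\end{equation}

\smallskip
\emph{Step 3: two easy cases.} By Lemma~\ref{lem:osc} we can always take $S=0$ and obtain
\begin{equation}\label{eq:easy}
H_A\lesssim\int\chi|\nabla U_j|+\sqrt K\,d_Q+\zeta\mu(B^+).
\end{equation}
We do so if $m$ is parallel. By (C2) and \eqref{eq:par}, the sum of the first terms over $\calA_i$ is then $\lessapprox\sw+d_T$.

We also do so if $|\hat M_Q-\hat M_T|>10^{-4}$. In that case
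\[
|M_Q|\lesssim|M_Q|-\hat M_T:M_Q\le\int(P_{j+L}\chi)\,(\mu-\hat M_T:\nabla U)\le\nu_T(B^+).
\]
The first term of \eqref{eq:easy} is at most $|M_Q|+d_Q$, so its sum is $\lessapprox d_T+d_j$.

\smallskip
\emph{Step 4: locating the sheet.} In the remaining case the second axis $b$ of the frame of $Q$ is a normal and $m$ is not parallel. After a rotation by $\pi$ we have $\xi\cdot b>1/4$, so the arms descend from their vertices. Define
\[
h(y_1)=\sup_{x\in Z\cap2B_Q}\big(x_2-|y_1-x_1|/100\big),
\]
and let $\Sigma$ and $\mu'$ be as in Lemma~\ref{lem:sheet} for $v=U_j=(f,g)$. Put
\[
\calN_i'=\calN_i\cap\{\dist(\cdot,Z)\ge2^{-L}r_i\},\qquad E^i=\bigcup\{E_\ell:2^{-L}r_i\le s_\ell\le2^{20}r_i\}.
\]
Since $|\nabla U_j|\le P_{j+L}\mu$, it suffices for a bound on $\mu'$ to consider the points $y$ within $2^{-L}$ of $B_Q\setminus\Sigma$. Those on the upper side lie in $\calN_i'$. For those on the lower side there is $x\in Z\cap2B_Q$ with
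\[
s:=x_2-y_2\ge|y_1-x_1|/100+2^{-L/2}/4 .
\]
The points of the arm of $x$ at heights $x_2-s/2$ and $x_2-2s$ show that $y$ is guarded by $E^i$ at the dyadic scale in $[s,2s)$. Applying Lemma~\ref{lem:guard} at $O(L)$ scales, we find
\begin{equation}\label{eq:mup}
\mu'\lessapprox\mu(B^+\cap\calN_i')+\mu(B^+\cap E^i)+\nu_T(B^+).
\end{equation}

By (C3) there is a vertex $x$ within $2\zeta$ of a highest point of $A$. Apply Lemma~\ref{lem:sheet} with $D=B(x-\xi,\alpha/2)$, for which $\int_D|\nabla U_j|\le\mu(B^+\cap E^i)$. We take $\bar U=(\bar f,\bar g)$ with $\bar f=\fint_Df$.

\smallskip
\emph{Step 5: the component $f$.} We claim that on $A+B_{3\zeta}$
\begin{equation}\label{eq:f}
|f-\bar f|\le\vartheta+CI_Q\qquad\text{for}\quad S=C\big(\zeta\mu(B^+)+L\Gamma+\mu(B^+\cap E^i)\big).
\end{equation}
At depth at most $10\zeta$ this follows from Lemma~\ref{lem:osc}. Let $y$ have depth $t\ge10\zeta$; note that $t\le0.8$. Fix a smooth probability density $\varphi$ on $(-\alpha/100,\alpha/100)$ and put
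\[
F(z)=\int\varphi(s)f(z_1,z_2+ts)\,ds .
\]
Incompressibility gives $\partial_1F(z)=t^{-1}\int\varphi'(s)(g-\bar g)(z_1,z_2+ts)\,ds$. By Lemma~\ref{lem:sheet}, the oscillation of $F$ along a horizontal chord of $B_{10}$ is therefore
\[
\lesssim t^{-1}(L\Gamma+\epsilon/t)\lesssim t^{-1}\big(L\Gamma+\zeta\mu(B^+)\big).
\]

The chords at depths $t/2$ and $3t/2$ meet the arm of $x$ at parameters between $0.3t$ and $7t$. Average $F$ over a piece of the chord of length $\alpha t/50$ about the intersection point. A chain of Poincar\'e inequalities along the arm shows that this average differs from $\bar f$ by $\lesssim t^{-1}\mu(B^+\cap E^i)$. This bounds $|F-\bar f|$ on the whole of both chords.

Finally, apply \eqref{eq:cone} to $\pm f$. Up to $CI_Q(y)$, the value $f(y)$ lies between the averages of $F$ over the pieces of these chords of length $t/10$ directly below and above $y$. This proves \eqref{eq:f}.

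\smallskip
\emph{Step 6: the component $g$.} Split $I_Q$ between $S_0$ and $e$ as in Lemma~\ref{lem:osc}. This adds $\lesssim\sqrt Kd_Q$ to $H_A$.

If $\kappa\le q$, put $g_0+g_1$ into $e$. The set $\partial A+B_{3\zeta}$ is foliated by the level sets of the signed distance to $\partial A$, which are convex curves. So this adds $\lesssim K\epsilon+\kappa L\Gamma$ to $H_A$.

If $\kappa>q$, use $\varsigma\partial_1g\ge-\nu_Q$ to compare $g(y)$ with its averages to the left and to the right:
\[
|g(y)-\bar g|\le\int_{|s|\le1/q}\big(qg_1+qg_0+\nu_Q\big)(y_1+s,y_2)\,ds .
\]
Put the first term into $S_0$ and the others into $e$. This adds $\lesssim qL\Gamma+K\epsilon+Kd_Q/q$ to $H_A$.

In both cases \eqref{eq:key} holds, and
\[
H_A\lessapprox\lambda\Gamma+q^5d_Q+\zeta\mu(B^+)+\mu(B^+\cap E^i),\qquad\lambda=\min(\kappa,q).
\]
Now $\lambda\sqrt{d_Q\mu'}\le q^5d_Q+q^{-5}\lambda^2\mu'$, and $q^{-5}\lambda^2\le\min(1,J\kappa/K)$. With \eqref{eq:mup} we get
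\[
H_A\lessapprox q^5d_Q+\frac{\kappa_i}K\mu(B^+)+\frac{J\kappa_i}K\mu(B^+\cap\calN_i')+q\,\mu(B^+\cap E^i)+\nu_T(B^+).
\]

\smallskip
\emph{Step 7: summation.} For fixed $i$, the discs $B^+$ lie in $\calN_i$ and have overlap $\lesssim L$ by (C2). Each point lies in $O(L)$ of the sets $\calN_i'$, and each $E_\ell$ occurs in $O(L)$ of the sets $E^i$. By \eqref{eq:plateau} and \eqref{eq:cores},
\[
\frac1J\sum_i\kappa_i\mu(\calN_i)+\sum_i\kappa_i\mu(\calN_i')\lessapprox\sm+G\sw,\qquad\sum_i\mu(E^i)\lessapprox J\sw .
\]
Including the patches of Step 3, the left side of \eqref{eq:goal} is thus
\[
\lessapprox\frac{q^5}J\sum_id_{k+L+i}+\frac{\sm+G\sw}K+q\sw+d_T .
\]
Since $q^5/J=\sqrt K$ and $G/K=J$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{The functional}

Fix $k_1\ge N$. For $1\le n\le G$ put $k_n=k_1+4J(n-1)$ and $P^n=P_{k_n+2J}$. A \emph{mixture} consists of $G$ generations. Generation $n$ is a finite family of bodies of size $2^{-k_n}$ with positive weights, together with a bounded Borel function $\sigma_n\ge0$, its \emph{loose mass}. Let $W_n$ be $\sigma_n$ plus the weighted sum of the coverages, let $\calR_n$ be the weighted sum of the rewards, and put $\overline W=\sum_nP^nW_n$.

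For $0\le\theta\le1$ the \emph{value} of the mixture is
\[
\sum_{n=1}^G\Big[\Big(1-\frac nG\Big)\int W_n+\frac2{c_1G}\calR_n\Big]-10\int(\overline W-\theta)_+ .
\]
We call the last term the penalty, and define $\calF(\theta)$ as the supremum of the values.

\begin{lemma}\label{lem:mixture}
The supremum may be restricted to mixtures in which there is no loose mass, all bodies are clean, $\overline W\lesssim1$, and the bodies of generation $n$ centred in any disc of radius $2^{-k_n}$ have total weight $\lesssim1$.
\end{lemma}

\begin{proof}
For $n=1,\dots,G$ in turn we perform four operations, none of which decreases the value. Write $R=2^{-k_n}$.

(i) Discard the bodies with nonpositive reward and clean the others. Add the coverage that was removed to $\sigma_n$.

(ii) Divide the torus into squares of side $2^{-24}R$. Clean bodies centred in one square all have $W\ge1$ on the concentric disc of radius $\alpha R/2$, because it lies in $E_0$. If their total weight is $1+\delta>1$, scale the weights to have sum $1$. Let $D$ be the concentric disc of radius $\alpha R/4$, and add the removed coverage, less $\delta\ind_D$, to $\sigma_n$. The penalty drops by $10\delta|D|$. The other terms drop by at most $\delta|D|+C\delta R^2/G$.

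(iii) Delete every body for which $B(c,3R)$ meets $\{\sum_{n'<n}P^{n'}W_{n'}\ge2\}$. The gradient of this sum is $\lesssim2^{2L-3J}/R$, so the sum is at least $1$ on all of $B(c,3R)$. Per unit weight, the penalty drops by $10\int W$. The other terms drop by at most $2\int W$, since a clean body has $\calR\le A_0\lesssim\int W$.

(iv) Remove $\sigma_n$. For $n=G$ nothing more is needed. For $n<G$, add to generation $n+1$ the translates of the standard body, with centres distributed in proportion to $P^n\sigma_n$ and with total coverage of integral $\int\sigma_n$. Since $\norm{\nabla P^n\sigma_n}_1\lesssim2^{k_n+2J}\int\sigma_n$, the function $\overline W$ changes by $\lesssim2^{-2J}\int\sigma_n$ in $L^1$. The same holds for a fine Riemann sum, which uses finitely many bodies. The value changes by at least
\[
\Big(-\frac1G+\frac2G-C2^{-2J}\Big)\int\sigma_n\ge0 .
\]

At the end, (ii) gives the bound on the weights and $W_n\lesssim1$. Together with (iii) this gives $\overline W\lesssim1$.
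\end{proof}

\begin{lemma}\label{lem:range}
If $N\le k_1$ and $k_G\le5N$, then
\[
\tfrac12\,\omega(\theta,2^{-6N})-\frac CG\le\int\theta-\calF(\theta)\le5\,\omega(\theta,2^{-N})+\frac1G .
\]
\end{lemma}

\begin{proof}
For the upper bound use the mixture consisting only of $\sigma_1=\theta$. For the lower bound take a mixture as in Lemma~\ref{lem:mixture}. Its value is at most
\[
\int\overline W+\frac CG-10\int(\overline W-\theta)_+\le\int\theta+\frac CG-\norm{\overline W-\theta}_1 .
\]
Since $|\nabla\overline W|\lesssim2^{5N+J+2L}$, we have $\omega(\theta,2^{-6N})\le2\norm{\overline W-\theta}_1+1/G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $u$ is smooth. After an affine change of $\theta$ we may assume $0\le\theta\le1$.

Fix a time $t$, write $u$ for $u(t,\cdot)$, and put
\[
\Phi_j=\int\norm{\nabla P_ju}_\diamond,\qquad\Delta(j,l)=\Phi_{j+l}-\Phi_{j-10}+C2^{-L}\norm{\nabla u}_1\quad(l\ge L).
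\]
We have $\norm{\nabla P_j(P_{j'}u-u)}_1\lesssim2^{j-j'}\norm{\nabla u}_1$. For large $C$ this and Jensen's inequality make $\Delta$ nonnegative. Summing over at most $6N$ consecutive $j$ and telescoping gives
\begin{equation}\label{eq:tele}
\sum_j\Delta(j,l)\lesssim l\,\norm{\nabla u}_1 .
\end{equation}

Take a mixture as in Lemma~\ref{lem:mixture}. In generation $n$ apply Proposition~\ref{prop:move} to each body, with $k=k_n$, $U=P^nu$ and grids that satisfy \eqref{eq:grid}. The mollification estimate above shows that
\[
\sum_{T\in\calQ}d_T\lesssim\Delta(k,2J),\qquad\sum_{Q\in\calQ_j}d_Q\lesssim\Delta(j,L)\quad(j\le k+J+3L).
\]
Let $W_{n,\tau}$ be the coverage of the moved bodies, with the old weights. Give the new mixture the loose mass $(W_n\circ X_\tau^{-1}-W_{n,\tau})_+$. Its $n$-th coverage is then $W_n\circ X_\tau^{-1}$ plus a nonnegative function whose integral is controlled by the proposition.

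We compare $P^n(W_n\circ X_\tau^{-1})$ with the transport of $P^nW_n$ by the true flow from $t$ to $t+\tau$. Their distance in $L^1$ is at most
\[
\tau\norm{P^n(U\cdot\nabla W_n)-u\cdot\nabla P^nW_n}_1+O(\tau^2)\lesssim\tau2^{2L-J}\norm{\nabla u}_1+O(\tau^2),
\]
by the Lipschitz bound on $W_n$. The penalty does not change when $\overline W$ and $\theta$ are both transported by the true flow.

Now sum \eqref{eq:E} over all bodies, with their weights. The sum of the terms $\sw$ over all generations is at most $\int\overline W|\nabla u|\lesssim\norm{\nabla u}_1$. For the other terms use the bound on the weights in each generation. All remainders are uniform over the mixtures considered, so
\begin{equation}\label{eq:step}
\calF(\theta_t)-\calF(\theta_{t+\tau})\lessapprox\tau\Big(\frac{\norm{\nabla u}_1}K+\frac1G\sum_{n=1}^G\Theta_{k_n}\Big)+O(\tau^2),
\end{equation}
where
\[
\Theta_k=J\Delta(k,2J)+\sqrt K\sum_{h=0}^{J+3L}(1+J2^{-h})\,\Delta(k+h,L).
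\]

Since $N=qJG$, the integers in $[N,5N)$ split into $4N/G$ progressions of length $G$ and step $4J$. Let $\overline\calF$ be the average of the corresponding functionals. By \eqref{eq:tele},
\[
\frac1{4N}\sum_{N\le k<5N}\Theta_k\lessapprox\frac{J^2+J\sqrt K}N\norm{\nabla u}_1\lesssim\frac{\norm{\nabla u}_1}K .
\]
Average \eqref{eq:step}, sum over a partition of $[0,t]$ and let its mesh tend to zero. This gives
\[
\overline\calF(\theta_0)-\overline\calF(\theta_t)\lessapprox\Lambda(t)/K .
\]
Since $\int\theta$ is conserved and $K=N^{6/11}$, Lemma~\ref{lem:range} yields
\[
\omega(\theta_t,2^{-6N})\le10\,\omega(\theta_0,2^{-N})+C(\log N)^C\,\frac{1+\Lambda(t)}{N^{6/11}} .
\]
For small $\delta$, choose the largest $q$ with $2^{-6N}\ge\delta$. Then $2^{-N}\le\delta^{1/7}$, and a) follows. For the remaining $\delta$ it is trivial.

For $BV$ fields we use Ambrosio's theorem \cite{Am}: bounded solutions of \eqref{eq:te} are unique and renormalized. Mollify $u$ in space and time. By uniqueness, the corresponding solutions converge weakly to $\theta_t$ at every time. The upper limit of their costs is at most $\Lambda(t)$, and $\omega(\cdot,\delta)$ is weakly lower semicontinuous. So a) passes to the limit.

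For b), multiply a) at $\delta=2^{-n}$ by $n^{a-1}$ and sum, using the trivial bound $\omega\le2\norm{\theta_0}_\infty$ when $n^\gamma\le1+\Lambda(t)$. Averaging Parseval's identity for $f(\cdot+h)-f$ over $|h|\le\delta$ gives
\begin{equation}\label{eq:tail}
\sum_{|\xi|\ge1/(2\delta)}|\hat f(\xi)|^2\lesssim\norm f_\infty\,\omega(f,\delta).
\end{equation}
Summing this with the same weights gives the bound on $\calV_a$. Part c) follows from b).
\end{proof}

\section{Discussion and corollaries}

\subsection{The two mixing scales}

As in \cite{Le}, the functional mixing scale is a negative Sobolev norm. For data with values $\pm1$ and a fixed $\kappa\in(0,1)$, the geometric mixing scale $\varepsilon(t)$ is the infimum of the radii $\varepsilon$ for which all averages of $\theta_t$ over discs of radius $\varepsilon$ have modulus at most $1-\kappa$.

\begin{prop}\label{prop:mix}
Let $b>11/6$, let $u$ be as in Theorem~\ref{thm:main}, and let $\theta_0\ne0$ be bounded with mean zero.
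\begin{enumerate}[label={\alph*)}]
\item There is $C=C(b,\theta_0)$ such that for all $s>0$
\[
\norm{\theta_t}_{\dot H^{-s}}\ge\tfrac12\norm{\theta_0}_2\exp\big(-Cs(1+\Lambda(t))^b\big).
\]
\item If $\theta_0$ takes the values $\pm1$, then $\varepsilon(t)\ge\exp(-C(1+\Lambda(t))^b)$, with $C=C(b,\theta_0,\kappa)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\gamma=1/b$ and $\delta=\exp(-C(1+\Lambda(t))^b)$. By Theorem~\ref{thm:main}, $\omega(\theta_t,\delta)$ is as small as we wish when $C$ is large. The $L^2$ norm is conserved, so by \eqref{eq:tail} at least half of its square lies at frequencies below $1/\delta$. This gives a). If $\theta_t$ is mixed at radius $\varepsilon$, then it differs everywhere by at least $\kappa$ from its averages at that radius. Hence $\omega(\theta_t,\varepsilon)\ge\kappa$, which forces $\varepsilon>\delta$.
\end{proof}

\subsection{Relation to earlier arguments}

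Huysmans and Said \cite{HS2} measure the variation of the direction of $\nabla u$ by differences of $L^1$ norms of its mollifications, and make them small by pigeonholing over scales. Our \eqref{eq:grid} and \eqref{eq:tele} follow that idea. We add the sum of the singular values to the norm in order to obtain the one-sided bound on $\partial_1g$. Lemma~\ref{lem:osc} is a perturbed form of the classical local boundedness of monotone maps; see \cite{AA}. Thin structures aligned with a shear go back to the anisotropic kernels of \cite{Am}. Here the alignment is not prescribed; it comes from the convexity of the patches.

Some change of functional is needed at $p=1$, because the singular integral estimate behind \eqref{eq:leger} fails in $L^1$ \cite[Section 6]{HSSS}. What replaces it is the pointwise bound $\overline W\lesssim1$. This bound makes the terms $\int W|\nabla U|$ summable over all generations.

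\subsection{The exponent}

The cost $K$ is compared with the number $N$ of dyadic scales in two places. The arms require $J\sqrt K\le N/K$. The patches require $N/K\ge K/\sqrt J$. The two conditions agree when $J=K^{1/3}$, which gives $N=K^{11/6}$. We have no example showing that this is optimal. The exact growth of the minimal cost of mixing remains open.

\end{document}
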